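\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.25cm]{geometry}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\std}{\mathrm{std}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\sn}{sn}

\title{The quantitative Darboux question}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53D10, 53D05, 53C20}

\begin{document}

\begin{abstract}
We prove that in a contact manifold of any dimension with a compatible metric, every geodesic ball of radius less than the convexity radius embeds in standard contact $\R^{2n+1}$. Etnyre, Komendarczyk and Massot had shown this in dimension three. We also prove a sharp lower bound for the Gromov width of a geodesic ball in an almost K\"ahler manifold.
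\end{abstract}

\maketitle

\section{Introduction}

By Darboux's theorem, all contact manifolds of a given dimension look alike at a small enough scale, but the theorem does not say what that scale is. A Riemannian metric $g$ on a contact manifold $(M^{2n+1},\xi)$ turns it into a number. The \emph{Darboux radius} $\delta(\xi,g)$ is the supremum of the radii $r<\inj(g)$ for which every open geodesic ball of radius $r$ is contactomorphic to an open subset of $(\R^{2n+1},\xi_{\std})$. For compatible metrics in dimension three, Etnyre, Komendarczyk and Massot proved that $\delta(\xi,g)$ is at least the convexity radius $\conv(g)$ \cite[Thm.~1.3]{EKM12}; this is one of the ingredients of their contact sphere theorem. They took up the higher dimensional problem in \cite{EKM16}, and that work leaves the following open.

\begin{question}[Quantitative Darboux question]
Does $\delta(\xi,g)\ge\conv(g)$ hold for compatible metrics in all dimensions? In particular, is the Darboux radius controlled by the injectivity radius and an upper curvature bound alone?
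\end{question}

We show that the answer is yes.

\begin{thm}\label{thm:main}
Let $(M^{2n+1},\xi)$ be a contact manifold with a complete compatible metric $g$. Then $\delta(\xi,g)\ge\conv(g)$. In particular, if $\sec(g)\le K$ with $K>0$, then
\[
\delta(\xi,g)\ge\min\Big\{\inj(g),\frac{\pi}{2\sqrt K}\Big\},
\]
and if $\sec(g)\le0$, then $\delta(\xi,g)=\inj(g)$.
\end{thm}

Here $g$ is \emph{compatible} with $\xi$ if there are a contact form $\alpha$, a complex structure $J$ on $\xi$ and a constant $\theta>0$ such that the Reeb field $R$ is a unit normal to $\xi$ and $g(u,v)=\theta^{-1}d\alpha(u,Jv)$ on $\xi$. Every cooriented contact structure has such metrics. The number $\conv(g)$ is the supremum of the radii $r<\inj(g)$ for which all geodesic spheres of radius $r$ have nonnegative second fundamental form, and $\xi_{\std}=\ker(dz+\sum x_j\,dy_j)$.

The best earlier estimate that we know for $n\ge2$ is \cite[Thm.~1.5]{EKM16}: if $|\sec(g)|\le K$, then
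\[
\delta(\xi,g)\ge\min\Big\{\frac{\inj(g)}{2},\ \frac{1}{208\,n^2\max(\sqrt K,\|[J,J]\|,\theta)}\Big\},
\]
where $[J,J]$ is the Nijenhuis tensor. Its authors expected the estimate to deteriorate as $\theta$ or $\|[J,J]\|$ grows. Theorem~\ref{thm:main} shows that neither of these matters, and nor do the dimension and the lower curvature bound. It was also shown in \cite[Thm.~1.1]{EKM16}, using holomorphic curves, that balls of radius less than $\conv(g)$ are tight. In dimension three, Eliashberg's classification \cite{Eli92} converts tightness into an embedding. No such classification is available in higher dimensions, where $\R^{2n+1}$ carries exotic tight structures \cite{FH}.

Our tool is the identity \eqref{eqn:levi} below, which Cristofaro-Gardiner \cite{CG} used to extend McDuff's symplectic Hadamard theorem \cite{McD} from K\"ahler to almost K\"ahler manifolds. It also settles the symplectic form of the quantitative Darboux question, with the best possible constant. Let $A_K(\ell)$ be the area of a disc of radius $\ell$ in the simply connected surface of constant curvature $K$. Recall that the \emph{Gromov width} $c_G$ of a symplectic manifold is the supremum of $\pi\rho^2$ over the Euclidean balls of radius $\rho$ and the same dimension that embed in it symplectically.

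\begin{thm}\label{thm:width}
Let $(X^{2n},\omega,J,g)$ be an almost K\"ahler manifold with $\sec(g)\le K$, and let $p\in X$. Suppose that $0<\ell\le\inj(g,p)$, that $\ell$ is finite, and that $\ell\le\pi/\sqrt K$ if $K>0$. Then
\[
c_G(B_p(\ell),\omega)\ge A_K(\ell).
\]
\end{thm}

Equality holds for surfaces of curvature $K$, for $\C^n$, and for $\C P^n$ with holomorphic curvature $K$, since in these cases the ball has volume $A_K(\ell)^n/n!$. For example, a closed connected almost K\"ahler manifold with $0<\sec(g)\le1$ has $\inj(g)\ge\pi$ by the theorems of Synge and Klingenberg \cite{Kli}. Its Gromov width is therefore at least $4\pi$, the width of $\C P^n$. For projective manifolds, bounds of this kind can be obtained from Seshadri constants \cite{MP,Laz,HT}. For nonintegrable $J$, curvature is known to bound the area of holomorphic curves from below (see e.g.\ \cite[\S4]{Vit}), but such a bound does not by itself produce a ball.

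Finally, Theorem~\ref{thm:main} has a global version, a contact Hadamard theorem.

\begin{thm}\label{thm:global}
Let $(M^{2n+1},\xi)$ be a connected contact manifold with a complete compatible metric $g$. Suppose that $M$ is simply connected with $\sec(g)\le0$, or noncompact with $\sec(g)>0$. Then $(M,\xi)$ is contactomorphic to $(\R^{2n+1},\xi_{\std})$.
\end{thm}

Tightness was known in the first case \cite[Cor.~1.2]{EKM16}, and for $n=1$ in the second \cite{GH}. The hypotheses here are restrictive, and we know no example satisfying them with $n\ge2$; compare Blair's conjecture on nonpositively curved compatible metrics \cite{Blair}. The first two theorems, by contrast, apply to every closed cooriented contact manifold and every closed symplectic manifold.

\subsection{On AI use}

This note, including its proofs, was written by an AI system, with \cite{CG} as its starting point. It has not been checked by a human reader or by a proof assistant. Borrowed ideas are credited where they are used.

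\section{The proof}

\subsection{Pseudoconvexity of convex hypersurfaces and the key estimate}

For a smooth function $F$ on an almost complex manifold $(W,J)$, write
\[
d^cF=-dF\circ J,\qquad L_F(v)=dd^cF(v,Jv).
\]
Along a regular level set $\Sigma$ of $F$, the complex tangencies $\eta=T\Sigma\cap JT\Sigma$ are the common kernel of $dF$ and $d^cF$. We call $\Sigma$ \emph{strictly pseudoconvex} if $L_F(v)>0$ for all nonzero $v\in\eta$. In that case $dd^cF$ is nondegenerate on $\eta$, so $\eta$ is a contact structure on $\Sigma$, with contact form $d^cF|_\Sigma$. We always give such a hypersurface this contact structure, which does not depend on the defining function.

If $J$ is compatible with a symplectic form $\omega$ and $G=\omega(\cdot,J\cdot)$, then
\begin{equation}\label{eqn:levi}
L_F(v)=\Hess_GF(v,v)+\Hess_GF(Jv,Jv).
\end{equation}
This is the key identity of \cite{CG}, where it is traced to Harvey and Lawson \cite{HL}. A proof is included in the appendix.

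Now let $g$ be a compatible metric on $(M,\xi)$. Take $W=\R\times M$, with coordinate $t$ on $\R$, and extend $J$ by $J\partial_t=R$. We measure lengths and Hessians on $W$ with the product metric $dt^2+g$, for which $J$ is an isometry, and we write $\bar v$ for the projection of $v\in TW$ to $TM$. Note that $d^ct=\alpha$, so the complex tangencies of $\{0\}\times M$ are $\xi$.

\begin{lemma}\label{lem:key}
If $F$ is a smooth function on $W$ and $dF(v)=dF(Jv)=0$, then
\begin{equation}\label{eqn:exact}
L_F(v)=\Hess F(v,v)+\Hess F(Jv,Jv)+\theta\,(\partial_tF)\,|v|^2.
\end{equation}
In particular, if $F=\psi(t)+u(x)$ with $\psi''\ge0$, then for such $v$
\begin{equation}\label{eqn:key}
L_F(v)\ge\theta\,\psi'(t)\,|v|^2+\Hess u(\bar v,\bar v)+\Hess u(\overline{Jv},\overline{Jv}).
\end{equation}
\end{lemma}

\begin{proof}
The symplectic form $\omega=\theta^{-1}d(e^{\theta t}\alpha)=e^{\theta t}(dt\wedge\alpha+\theta^{-1}d\alpha)$ is compatible with $J$, and the associated metric is $G=e^{\theta t}(dt^2+g)$. By the formula for the Levi-Civita connection under a conformal change,
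\[
\Hess_GF(v,v)=\Hess F(v,v)-\theta\,dt(v)\,dF(v)+\tfrac{\theta}{2}(\partial_tF)\,|v|^2.
\]
Add this to the same formula for $Jv$. The middle terms vanish by hypothesis, so \eqref{eqn:levi} gives \eqref{eqn:exact}. For \eqref{eqn:key}, use $\Hess F=\psi''dt^2+\Hess u$.
\end{proof}

\subsubsection{Relation to the work of Etnyre, Komendarczyk and Massot}

For $F$ independent of $t$, formula \eqref{eqn:exact} is due to them \cite[Prop.~3.2]{EKM16}. It shows that the cylinder $\R\times S$ over a convex hypersurface $S$ is pseudoconvex, and they use this cylinder as a barrier for holomorphic discs. The last term of \eqref{eqn:exact} allows a different use. It lets us bend the slice $\{0\}\times M$ downwards until it is asymptotic to the cylinder, keeping it strictly pseudoconvex throughout. We will see that the resulting hypersurface is a copy of $(\R^{2n+1},\xi_{\std})$.

\subsection{Gray deformation of capped cylinders}

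Let $N$ be a manifold and $\kappa>0$. Consider a pair $(J,u)$, where $J$ is an almost complex structure on $\R\times N$ invariant under translation in $t$, and $u$ is a smooth function on $N$. We call the pair \emph{$\kappa$-admissible} if $\{u\le1\}$ is compact, $1$ is a regular value of $u$, and both level sets
\[
\{u=1\}\subset\R\times N\qquad\text{and}\qquad\Sigma=\{e^{\kappa t}+u=1\}\subset\R\times N
\]
are strictly pseudoconvex. We call $\Sigma$ the \emph{capped cylinder} of the pair. It is not compact, but Gray's theorem still holds for it.

\begin{lemma}\label{lem:gray}
Let $(J_s,u_s)$, $s\in[0,1]$, be a smooth family of $\kappa$-admissible pairs, with all the sets $\{u_s\le1\}$ contained in one compact subset of $N$. Then the capped cylinders $\Sigma_0$ and $\Sigma_1$ are contactomorphic.
\end{lemma}

\begin{proof}
Put $F_s=e^{\kappa t}+u_s$ and $\lambda_s=-dF_s\circ J_s$, let $\eta_s=\ker dF_s\cap\ker\lambda_s$, and let a dot denote $\partial/\partial s$. Define a vector field $V_s$ along $\Sigma_s$ by
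\begin{equation}\label{eqn:gray}
dF_s(V_s)=-\dot F_s,\qquad\lambda_s(V_s)=0,\qquad(\iota_{V_s}d\lambda_s+\dot\lambda_s)|_{\eta_s}=0.
\end{equation}
The first two equations determine $V_s$ modulo $\eta_s$. The third then determines it completely, since $d\lambda_s$ is nondegenerate on $\eta_s$.

Suppose the flow $\varphi_s$ of $V_s$ exists for all $s\in[0,1]$, in both directions. By the first equation it is a diffeomorphism $\Sigma_0\to\Sigma_s$. By the second equation and Cartan's formula,
\[
\frac{d}{ds}\varphi_s^*\lambda_s=\varphi_s^*(\iota_{V_s}d\lambda_s+\dot\lambda_s),
\]
and by the third this is a multiple of $\varphi_s^*\lambda_s$. So $\varphi_s$ is a contactomorphism.

To see that the flow exists, put $\rho=e^{\kappa t}$ and identify $T_{(t,x)}(\R\times N)$ with $\R\oplus T_xN$. With $d^c$ taken with respect to $J_s$, we have $\dot F_s=\dot u_s$ and
\begin{gather*}
dF_s=\kappa\rho\,dt+du_s,\qquad\lambda_s=\kappa\rho\,d^ct+d^cu_s,\\
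d\lambda_s=\kappa\rho\,(\kappa\,dt\wedge d^ct+dd^ct)+dd^cu_s.
\end{gather*}
These expressions, and also $\dot\lambda_s$, are affine in $\rho$ with translation invariant coefficients. Thus \eqref{eqn:gray} is a linear system that depends continuously on a point of the compact set
\[
\{(s,\rho,x):\ \rho\ge0,\ \rho+u_s(x)=1\}.
\]
It is uniquely solvable at $\rho=0$ too, because there $du_s\ne0$ and the cylinder $\{u_s=1\}$ is strictly pseudoconvex. Hence $V_s$ is uniformly bounded in any translation invariant metric. A trajectory therefore keeps $t$ bounded, and its projection to $N$ stays in a compact set, so it cannot escape.
\end{proof}

\subsubsection{The flat model}

\begin{lemma}\label{lem:model}
In $\C\times\C^n$, with coordinates $(t+iq,w)$, the hypersurface $\{e^t+q^2+|w|^2=1\}$ is contactomorphic to $(\R^{2n+1},\xi_{\std})$.
\end{lemma}

\begin{proof}
For $w=x+iy$ write $\lambda_0(w)=\sum(x_j\,dy_j-y_j\,dx_j)$. The contact form is the restriction of
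\[
\lambda=e^t\,dq-2q\,dt+2\lambda_0(w).
\]
Let $\zeta(t)=\exp(2e^{-t})$ and $\nu(t)=e^{-t}\zeta(t)$, and set $z=\zeta q$ and $\tilde w=\sqrt{2\nu}\,w$. Then $(t,z,\tilde w)$ are global coordinates. Since $\zeta'=-2\nu$, we have
\[
\nu\lambda=dz+\lambda_0(\tilde w).
\]
In the new coordinates the hypersurface is
\[
e^t+\frac{z^2}{\zeta(t)^2}+\frac{|\tilde w|^2}{2\nu(t)}=1.
\]
For fixed $(z,\tilde w)$, the left side has positive $t$-derivative, tends to $0$ as $t\to-\infty$, and is at least $1$ at $t=0$. So $(z,\tilde w)$ maps the hypersurface diffeomorphically onto $\R\times\C^n$. Finally, with $\tilde w=\tilde x+i\tilde y$, the form $dz+\lambda_0(\tilde w)=d(z-\tilde x\cdot\tilde y)+\sum2\tilde x_j\,d\tilde y_j$ is standard.
\end{proof}

\subsection{The rest of the proof}

By a \emph{convex exhaustion} of a connected open set $U\subset M$ we mean a smooth proper map $f:U\to[0,b)$, where $0<b\le\infty$, with minimum $0$ and positive definite Hessian. Every critical point of $f$ is a nondegenerate local minimum. The basins of these points under the downward gradient flow are open, disjoint and cover $U$. So there is just one critical point, and the sublevel sets are connected.

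\begin{prop}\label{prop:cap}
Let $f:U\to[0,b)$ be a convex exhaustion and let $0<a<c<b$. Let $\chi:[0,\infty)\to[0,\infty)$ be smooth, convex and nondecreasing, with $\chi=0$ on $[0,a]$ and $\chi(c)=1$. Then for some $\kappa>0$ the hypersurface
\[
\Sigma=\{e^{\kappa t}+\chi(f)=1\}\subset\R\times U
\]
is contactomorphic to $(\R^{2n+1},\xi_{\std})$. Consequently $(\{f<a\},\xi)$ is contactomorphic to an open subset of $(\R^{2n+1},\xi_{\std})$.
\end{prop}

\begin{proof}
The last assertion follows from the first, since $\{0\}\times\{f<a\}$ is open in $\Sigma$ and its complex tangencies are $\xi$.

We begin with an observation. Let $\tilde\chi$ be smooth, convex and nondecreasing, with $\tilde\chi(0)=0$ and $\tilde\chi(c)\ge1$, and put $u=\tilde\chi(f)$. Then $(J,u)$ is $\kappa$-admissible for every $\kappa>0$, and $\{u\le1\}\subset\{f\le c\}$. Indeed,
\[
\Hess u=\tilde\chi'\Hess f+\tilde\chi''df^2\ge0,
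\]
so the capped cylinder is strictly pseudoconvex by \eqref{eqn:key}. By convexity, $\tilde\chi'>0$ wherever $\tilde\chi\ge1$. This gives the inclusion, and shows that $du\ne0$ and $\Hess u>0$ along $\{u=1\}$. For $v\ne0$ the vectors $\bar v$ and $\overline{Jv}$ are not both zero, so \eqref{eqn:key} with $\psi=0$ shows that the cylinder is strictly pseudoconvex.

We now connect $\Sigma$ to the flat model by three applications of Lemma~\ref{lem:gray}. Let $p$ be the minimum of $f$ and let $Q(x)=\frac12\Hess_pf(x,x)$ on $T_pM$. Choose $\Lambda$ so that $Q(x)>2$ for $|x|\ge\Lambda/2$, and let $N\subset T_pM$ be the open ball of radius $\Lambda$. For small $\sigma>0$ define
\[
\Psi_\sigma(t,x)=(\sigma t,\exp_p(\sigma x)),\qquad J_\sigma=\Psi_\sigma^*J,\qquad u_\sigma(x)=\sigma^{-2}f(\exp_p(\sigma x)).
\]
In normal coordinates the matrix of $J_\sigma$ at $x$ is the matrix of $J$ at $\sigma x$. Hence $J_\sigma$ extends smoothly to $\sigma=0$, where it is the constant orthogonal complex structure $J_0$ on $\R\oplus T_pM$. By Taylor's theorem $u_\sigma$ extends smoothly as well, with $u_0=Q$. Fix $\sigma_0\in(0,\sqrt c)$ so small that, for $0<\sigma\le\sigma_0$, the map $\Psi_\sigma$ embeds $\R\times N$ in $\R\times U$ and $u_\sigma>1$ on $\{\Lambda/2\le|x|<\Lambda\}$. Since $\{f\le\sigma^2\}$ is connected, it then lies in $\exp_p(\sigma N)$. Put $\kappa=1/\sigma_0$.

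\emph{Step 1.} By the observation, the pairs $\big(J,(1-s)\chi(f)+sf/\sigma_0^2\big)$ are $\kappa$-admissible, with sublevel sets inside $\{f\le c\}$. So $\Sigma$ is contactomorphic to $\{e^{t/\sigma_0}+f/\sigma_0^2=1\}$. The map $\Psi_{\sigma_0}$ identifies this with the capped cylinder $\{e^t+u_{\sigma_0}=1\}$ for $J_{\sigma_0}$.

\emph{Step 2.} For $0<\sigma\le\sigma_0$, the pair $(J_\sigma,u_\sigma)$ is $1$-admissible, because it is the pullback of the $(1/\sigma)$-admissible pair $(J,f/\sigma^2)$. Moreover $(J_0,Q')$ is $1$-admissible for every positive definite quadratic form $Q'$, by \eqref{eqn:levi} for the flat metric. This covers $\sigma=0$. All the sets $\{u_\sigma\le1\}$ lie in $\{|x|\le\Lambda/2\}$. So $\Sigma$ is contactomorphic to $\{e^t+Q=1\}$ for $J_0$.

\emph{Step 3.} The $1$-admissible pairs $(J_0,(1-s)Q+s|x|^2)$ on $\R\times T_pM$ connect this to $\{e^t+|x|^2=1\}$. Identify $\R\oplus T_pM$ unitarily with $\C\times\C^n$, so that $\partial_t$ and $R$ become $1$ and $i$ in the first factor. The last hypersurface is then the one in Lemma~\ref{lem:model}.
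\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\ell<\inj(g)$ and that all geodesic spheres of radius $\ell$ have nonnegative second fundamental form. Fix $p\in M$ and let $r_p$ be the distance from $p$. We claim that $r_p^2$ is a convex exhaustion of $B_p(\ell)$.

Let $x\ne p$ be a point of this ball. Extend the geodesic from $p$ to $x$ backwards to a geodesic of length $\ell$, starting at a point $p'$. Let $v\in T_xM$ be nonzero and orthogonal to this geodesic, and let $Y$ be the Jacobi field with $Y(p)=0$ and $Y(x)=v$. Then $\Hess r_p(v,v)$ is the index form of $Y$. Replacing $Y$ by zero between $p'$ and $p$ gives a field with a corner at $p$, which is not a Jacobi field. The segment from $p'$ to $x$ has no conjugate points, so the index lemma gives
\[
\Hess r_p(v,v)>\Hess r_{p'}(v,v)\ge0.
\]
Hence $\Hess r_p^2=2\,dr_p^2+2r_p\Hess r_p$ is positive definite at $x$. At $p$ it equals $2g$. This proves the claim.

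By Proposition~\ref{prop:cap}, every ball of radius less than $\ell$ embeds in $(\R^{2n+1},\xi_{\std})$. Thus $\delta(\xi,g)\ge\conv(g)$. The remaining statements follow from Hessian comparison \cite[Thm.~11.7]{Lee}, which bounds the second fundamental form of a sphere of radius $r$ below by $\sqrt K\cot(\sqrt Kr)$, or by $1/r$ when $\sec(g)\le0$.
\end{proof}

\subsection{Complete manifolds}

Under either hypothesis of Theorem~\ref{thm:global}, $M$ has a convex exhaustion $f:M\to[0,\infty)$ with $|df|$ bounded. In the first case take $f=\sqrt{1+r_p^2}-1$. In the second, use the theorem of Greene and Wu that a complete noncompact manifold of positive sectional curvature has a smooth, Lipschitz, strictly convex exhaustion function \cite[Thm.~1]{GW}. We use nothing else about the curvature.

Let $D\subset\R^{2n+1}$ be the closed unit ball. A \emph{Darboux ball} is the image of $D$ under a contact embedding defined near $D$. Composing with $(x,y,z)\mapsto(x,-y,-z)$ if necessary, we may take the embedding to preserve coorientations.

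\begin{prop}\label{prop:complete}
For every $a>0$, the set $\{f\le a\}$ lies in the interior of a Darboux ball in $(M,\xi)$.
\end{prop}

\begin{proof}
Take $c$, $\chi$, $\kappa$ and $\Sigma$ as in Proposition~\ref{prop:cap}. As $\Sigma$ is standard, it contains a Darboux ball $D'$ with $\{0\}\times\{f\le a\}$ in its interior. Now $\Sigma$ is the graph $\{t+k(f)=0\}$ over $\{f<c\}$, where $k=-\kappa^{-1}\log(1-\chi)$ is convex and nondecreasing on $[0,c)$. A neighborhood of $D'$ lies over $\{f\le c'\}$ for some $c'<c$. By cutting off $k''$, we obtain a smooth, convex, nondecreasing function $\tilde k$ on $[0,\infty)$ that equals $k$ on $[0,c']$ and has bounded derivative. Put $h=\tilde k(f)$. Then $\Hess h\ge0$, and $|dh|\le C$ for some constant $C$.

By \eqref{eqn:key}, each graph $\Gamma_s=\{t+sh=0\}$, $s\in[0,1]$, satisfies
\begin{equation}\label{eqn:graph}
L_{t+sh}(v)\ge\theta|v|^2
\end{equation}
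on its complex tangencies. Parametrize it by $i_s(x)=(-sh(x),x)$. Let $\phi$ be the endomorphism of $TM$ that equals $J$ on $\xi$ and kills $R$. Since $d^ch=-dh\circ\phi-dh(R)\,dt$, the induced contact forms on $M$ are
\[
\beta_s=i_s^*d^c(t+sh)=\alpha-s\,dh\circ\phi+s^2\,dh(R)\,dh.
\]
In particular $|\dot\beta_s|\le C+2C^2$.

Gray's vector field $X_s\in\ker\beta_s$ is defined by $\iota_{X_s}d\beta_s=-\dot\beta_s$ on $\ker\beta_s$. Put $v=di_s(X_s)$. Then $Jv$ is also a complex tangency of $\Gamma_s$, so $Jv=di_s(\overline{Jv})$ with $\overline{Jv}\in\ker\beta_s$. By \eqref{eqn:graph},
\[
\theta|v|^2\le d\beta_s(X_s,\overline{Jv})=-\dot\beta_s(\overline{Jv})\le(C+2C^2)|v|.
\]
Hence $|X_s|\le|v|\le(C+2C^2)/\theta$. As $g$ is complete, the flow of $X_s$ exists, and it gives a contactomorphism $(M,\xi)\to\Gamma_1$. On $\{f\le a\}$ we have $h=0$ and $X_s=0$, so there this map is $x\mapsto(0,x)$. Since $\Gamma_1$ contains a neighborhood of $D'$ in $\Sigma$, the preimage of $D'$ is the required ball.
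\end{proof}

We finish with a standard telescoping argument; compare \cite{Brown}, and \cite{CKS} for contact charts. It uses the contact disc theorem \cite[Thm.~2.6.7]{Geiges}: two coorientation preserving contact embeddings of $D$ into a connected contact manifold differ by an ambient contact isotopy. By cutting off its Hamiltonian, we can take the isotopy to be compactly supported.

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Let $\Delta_\ell(x,y,z)=(\ell x,\ell y,\ell^2z)$, a contactomorphism, and let $D_\ell=\Delta_\ell(D)$. Start with any coorientation preserving contact embedding $e_1:D_1\to M$, and suppose that $e_j:D_{\ell_j}\to M$ has been defined. By Proposition~\ref{prop:complete} there is a Darboux ball $e(D)$ whose interior contains $e_j(D_{\ell_j})$ and $\{f\le j\}$. Put $\ell_{j+1}=\ell_j+1$.

Both $\Delta_{1/\ell_{j+1}}$ and $e^{-1}\circ e_j$ embed $D_{\ell_j}$ in the interior of $D$. So there is a compactly supported contactomorphism $\varphi$ of this interior with $\varphi\circ\Delta_{1/\ell_{j+1}}=e^{-1}\circ e_j$ on $D_{\ell_j}$. Then $e_{j+1}=e\circ\varphi\circ\Delta_{1/\ell_{j+1}}$ is a contact embedding of $D_{\ell_{j+1}}$ that extends $e_j$ and has image $e(D)$. Together the maps $e_j$ define a contactomorphism from $\R^{2n+1}$ onto $M$.
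\end{proof}

\subsection{Moser deformation and the Gromov width}

The plan is to concentrate almost all the area of the model disc in a tiny neighborhood of $p$, where $J$ is nearly constant. Concentrating a K\"ahler form at a point in this way is familiar from the theory of Seshadri constants \cite{MP,Laz}. The identity \eqref{eqn:levi} lets us do it without integrability.

Work in the setting of Theorem~\ref{thm:width}, on $B=B_p(\ell)$, with $r$ the distance from $p$. Let $\sn$ solve $\sn''+K\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and put $m(r)=\int_0^r\sn$. Then
\[
A_K=2\pi m,\qquad\sn'=1-Km,\qquad\sn^2=m(2-Km).
\]
We regard $m$ as a smooth proper map $B\to[0,m_0)$, where $m_0=m(\ell)$ satisfies $Km_0\le2$. Hessian comparison \cite[Thm.~11.7]{Lee} gives $\Hess m\ge(1-Km)\,g$. So by \eqref{eqn:levi},
\begin{equation}\label{eqn:m}
L_m(v)\ge2(1-Km)|v|^2.
\end{equation}

\begin{prop}\label{prop:moser}
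Let $\mu:[0,m_0)\to[0,m_0)$ be smooth, with $\mu(0)=0$, $\mu'>0$, $\mu(m)\ge m$, and $\mu(m)=m$ near $m_0$. Put
\[
w(m)=\frac{\mu(m)-m}{m(2-Km)},\qquad\omega_\mu=\omega+d\big(w(m)\,d^cm\big).
\]
Then $(B,\omega_\mu)$ is symplectomorphic to $(B,\omega)$.
\end{prop}

\begin{proof}
The function $w$ is smooth and nonnegative, and it vanishes near $m_0$. Let $v$ be a unit vector. Since $|dm|^2=m(2-Km)$, there is $\tau\in[0,1]$ with
\[
(dm\wedge d^cm)(v,Jv)=dm(v)^2+dm(Jv)^2=\tau\,m(2-Km).
\]
Put $T=1+2(1-Km)w$. Differentiating $\mu=m+m(2-Km)w$ gives $\mu'=T+m(2-Km)w'$. So by \eqref{eqn:m},
\[
\omega_\mu(v,Jv)\ge T+\tau\,m(2-Km)w'=(1-\tau)T+\tau\mu'.
\]
If $Km\le1$, then $T\ge1$. If $Km>1$, then $\mu<m_0\le2/K$ gives $w<1/(Km)$, and so $T>(2-Km)/(Km)>0$. Thus $\omega_\mu$ tames $J$, and so does every convex combination of $\omega$ and $\omega_\mu$. These forms are therefore symplectic. As $w(m)\,d^cm$ has compact support in $B$, Moser's argument applies.
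\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:width}]
Fix $0<a<a'<a''<m_0$. For each $\epsilon\in(0,1)$ choose $\mu$ as in Proposition~\ref{prop:moser} with $\mu(m)=m/\epsilon^2$ on $[0,\epsilon^2a'']$. This is possible because $a''<m_0$.

Let $\Psi_\epsilon(x)=\exp_p(\epsilon x)$ on the ball $E=\{|x|^2\le2a'\}\subset T_pX$. As $\epsilon\to0$ we have, in $C^\infty(E)$,
\[
\epsilon^{-2}\,m\circ\Psi_\epsilon\to\tfrac12|x|^2,\qquad\Psi_\epsilon^*J\to J_p,\qquad\Psi_\epsilon^*\omega\to0.
\]
So for small $\epsilon$ we have $m\le\epsilon^2a''$ on $\Psi_\epsilon(E)$, and there
\[
w(m)\,d^cm=\frac{1-\epsilon^2}{2-Km}\,d^c(\epsilon^{-2}m).
\]
It follows that $\Psi_\epsilon^*\omega_\mu\to\frac14dd^c|x|^2=\omega_p$ in $C^\infty(E)$.

The radial primitive of $\Psi_\epsilon^*\omega_\mu-\omega_p$ then tends to zero, and so does Moser's vector field for the linear path between these two forms. For small $\epsilon$ its flow keeps $\{|x|^2\le2a\}$ inside $E$. This embeds $(\{|x|^2\le2a\},\omega_p)$ symplectically in $(B,\omega_\mu)$, and hence in $(B,\omega)$. Thus $c_G(B,\omega)\ge2\pi a$ for all $a<m_0$, and $2\pi m_0=A_K(\ell)$.
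\end{proof}

\section{Appendix: a variational derivation of \texorpdfstring{\eqref{eqn:levi}}{the Levi identity}}

The first step below is as in the appendix of \cite{CG}. The second is the usual first variation argument for a calibration.

\begin{proof}[Proof of \eqref{eqn:levi}]
Let $Z$ be the $G$-gradient of $F$ and $\varphi_s$ its local flow. For any vector $y$ we have $\omega(Z,y)=-G(Z,Jy)=d^cF(y)$. Since $\omega$ is closed, $dd^cF=\mathcal L_Z\omega$.

Fix a tangent vector $v$ and put $v_s=d\varphi_s(v)$ and $y_s=d\varphi_s(Jv)$. The function
\[
\tfrac12|v_s|_G^2+\tfrac12|y_s|_G^2-\omega(v_s,y_s)=\tfrac12|Jv_s-y_s|_G^2
\]
is nonnegative and vanishes at $s=0$, so its derivative there is zero. At $s=0$, the derivatives of the three terms on the left are $\Hess_GF(v,v)$, $\Hess_GF(Jv,Jv)$ and $-(\mathcal L_Z\omega)(v,Jv)$. This is \eqref{eqn:levi}.
\end{proof}

\end{document}
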